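\documentclass[11pt]{amsart}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage{amssymb,amsthm}
\usepackage{tikz}
\usepackage[linktocpage]{hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\Gamma}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\orb}{\mathrm{orb}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
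\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{On K\"ahler extensions by surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that whenever a surface group of genus $g\geq 2$ is normal in the fundamental group of a compact K\"ahler manifold $X$, the conjugation action on it is the monodromy of a holomorphic family of pointed curves over $X$. Nothing is assumed about the quotient. It follows that a surface-by-surface group is K\"ahler only if it comes from a holomorphic family of curves over a curve, which answers a question of Hughes, Llosa Isenrich, Py, Stover and Vidussi. The same holds for iterated extensions. On the other hand, the quotient need not be K\"ahler: we construct a group with no K\"ahler subgroup of finite index whose product with the surface group of genus six is K\"ahler. The main tools are harmonic maps to Teichm\"uller space and Hirzebruch's covers of line arrangements.
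\end{abstract}
\maketitle

\section{Introduction}

A \emph{K\"ahler group} is the fundamental group of a compact connected K\"ahler manifold. Throughout, $\Sigma_g$ is the closed oriented surface of genus $g\geq 2$ and $S_g=\pi_1(\Sigma_g)$. We study exact sequences
\begin{equation}\label{Extension}
1\rightarrow S_g\rightarrow E\rightarrow Q\rightarrow 1
\end{equation}
in which $E$ is K\"ahler and $Q$ is arbitrary. Conjugation gives a homomorphism $\kappa:E\to\Aut(S_g)$, which induces the \emph{monodromy} $\rho:Q\to\Out(S_g)$. Since $S_g$ has trivial center, $\rho$ determines the extension, and the preimage of $\ker\rho$ in $E$ is $S_g\times\ker\rho$.

There is one evident source of examples. By a \emph{family} of genus $g$ we mean a proper holomorphic submersion $\mathcal{C}\to B$ whose fibers are connected curves of genus $g$. If $B$ is compact K\"ahler then so is $\mathcal C$, because the relative canonical bundle is ample on the fibers. Thus $\pi_1(\mathcal C)$ is a K\"ahler extension of $\pi_1(B)$ by $S_g$.

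\begin{question}\label{Q} Suppose the group $E$ in $(\ref{Extension})$ is K\"ahler.
\begin{enumerate}
\item[(a)] Is the action of $E$ on $S_g$ the monodromy of a family?
\item[(b)] Does the whole sequence come from a family over a compact K\"ahler manifold with fundamental group $Q$, at least after passing to subgroups of finite index?
\end{enumerate}
\end{question}

We settle both parts. The answer to (a) is yes, and this is our main theorem.

\begin{thm}\label{Main} Let $E$ be any extension as in $(\ref{Extension})$. Let $X$ be a compact K\"ahler manifold and $\phi:\pi_1(X)\to E$ a surjection with finitely generated kernel, for instance an isomorphism. Then there is a family $\mathcal C\to X$ of genus $g$ with a holomorphic section, such that the monodromy action of $\pi_1(X)$ on the fundamental group of the pointed fiber is isomorphic to $\kappa\circ\phi$. In particular, $\rho(Q)$ preserves the orientation of $\Sigma_g$.
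\end{thm}

\begin{corollary}\label{Monodromy} \leavevmode
\begin{enumerate}
\item A subgroup of $\Out(S_g)$ is the monodromy group of some K\"ahler extension $(\ref{Extension})$ if and only if it is the monodromy group of a family over a closed Riemann surface.
\item If $E$ is K\"ahler and $Q$ acts on $H_1(S_g;\Z)$ through a virtually solvable group, then $S_g\times\ker\rho$ has finite index in $E$.
\end{enumerate}
\end{corollary}

\begin{rmk} Some hypothesis on $\ker\phi$ is needed, since every finitely generated group is a quotient of a surface group.
\end{rmk}

Bregman and Zhang \cite{BZ16} proved that a K\"ahler extension (\ref{Extension}) with $Q$ abelian is virtually a product. The strongest later result that we know of is due to Nicol\'as \cite{Nic21}. He reached the same conclusion for any $Q$, provided that the monodromy preserves a nontrivial conjugacy class of $S_g$. As he points out, this parallels a theorem of Shiga \cite{Shi97} on the monodromy of families. By Corollary \ref{Monodromy}, every restriction on the monodromy groups of families over closed curves applies to K\"ahler extensions, and there are no other restrictions on these groups.

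Part (b) has a positive answer when $Q$ is itself built from surface groups.

\begin{thm}\label{Realization} Let $1=N_0<N_1<\dots<N_n=E$ be normal subgroups of $E$ such that each $N_k/N_{k-1}$ is a surface group of genus at least $2$. Then $E$ is K\"ahler if and only if there is a tower of families
\[B_n\to B_{n-1}\to\dots\to B_1\to B_0=\{\mathrm{point}\}\]
which induces $E\to E/N_1\to\dots\to E/N_n$ on fundamental groups. Moreover, every aspherical compact K\"ahler manifold with fundamental group $E$ is biholomorphic to the top $B_n$ of such a tower.
\end{thm}

For $n=2$ this says that a K\"ahler surface-by-surface group with infinite monodromy is the fundamental group of a Kodaira fibration. Hughes, Llosa Isenrich, Py, Stover and Vidussi asked whether this is so in \cite[\S 8]{HLPSV25}. It was known when the K\"ahler manifold is assumed to be an aspherical surface, by work of Kapovich \cite{Kap98}, Kotschick \cite{Kot99} and Hillman \cite{Hil00}.

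In general the answer to (b) is no, even when the monodromy is trivial.

\begin{thm}\label{Counter} There is a finitely presented group $Q$ such that $S_6\times Q$ is the fundamental group of a smooth complex projective variety, while no finite index subgroup of $Q$ is K\"ahler.
\end{thm}

Thus the base $X$ in Theorem \ref{Main} cannot be replaced by a compact K\"ahler manifold with fundamental group $Q$. Also, a K\"ahler direct factor cannot in general be cancelled from a K\"ahler group. Finite covers give the same statement for $S_{5k+1}\times Q$ with $k\geq1$; we do not treat the other genera.

\section{Restrictions on K\"ahler groups}

In this section $X$ is a compact K\"ahler manifold with universal cover $\wt X$. A \emph{fibration} is a surjective holomorphic map $f:X\to C$ with connected fibers onto a closed Riemann surface. The multiple fibers define an orbifold structure on $C$, and for any smooth fiber $D$ the sequence
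\begin{equation}\label{OrbSequence}
\pi_1(D)\to\pi_1(X)\to\pi_1^{\orb}(C)\to1
\end{equation}
is exact \cite[Lemma 4.2]{Cat03}. The group $\pi_1^{\orb}(C)$ is virtually abelian or cocompact Fuchsian. In the second case every infinite, finitely generated, normal subgroup has finite index.

\begin{thm}[Napier--Ramachandran \cite{NR01}, Catanese \cite{Cat03}]\label{Fibration} Every surjection $\pi_1(X)\to S_g$ with finitely generated kernel is induced by a fibration onto a curve of genus $g$.
\end{thm}

The second restriction comes from harmonic maps. Let $(\mathcal D,\G)$ be one of the following:
\begin{itemize}
\item the complex hyperbolic plane and a torsion-free cocompact lattice of holomorphic isometries;
\item the Teichm\"uller space $\T_{g,p}$ of $\Sigma_g$ with $p\in\{0,1\}$ marked points, with the Weil--Petersson metric, and the mapping class group.
\end{itemize}
Call $\theta:\pi_1(X)\to\G$ \emph{large} if its image has finite index in the first case, and contains two independent pseudo-Anosov classes in the second.

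\begin{thm}[Siu \cite{Siu80}, Daskalopoulos--Mese \cite{DM21}]\label{Harmonic} If $\theta$ is large, there is a smooth $\theta$-equivariant pluriharmonic map $u:\wt X\to\mathcal D$. In holomorphic coordinates on $\mathcal D$ it satisfies
\begin{equation}\label{SiuIdentity}
\partial u^\alpha\wedge\partial\overline{u^\beta}=0\qquad\text{for all }\alpha,\beta.
\end{equation}
If $u$ has real rank at least $3$ at some point, then it is holomorphic or antiholomorphic.
\end{thm}

In the first case existence is due to Eells and Sampson. The second case is \cite[Corollary 1.3]{DM21}, which builds on \cite{DW03}. The vanishing of Siu's curvature term stated there amounts to (\ref{SiuIdentity}), because the Weil--Petersson curvature is strongly negative \cite{Sch86}. Rank will always mean real rank. We also use three standard facts.
\begin{enumerate}
\item[(H1)] A harmonic map between connected K\"ahler manifolds which is holomorphic on a nonempty open set is holomorphic \cite{Siu80}.
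\item[(H2)] A harmonic map of rank at most $1$ everywhere has its image in a geodesic \cite{Sam78}.
\item[(H3)] Two harmonic maps from $\wt X$ to $\mathcal D$, or to $\Hy^2$, which are equivariant for the same homomorphism coincide if one of them has rank at least $2$ somewhere \cite{Har67}.
\end{enumerate}
The proof of (H3) uses only negative curvature and the convexity of the distance function. It therefore applies to the Weil--Petersson metric, which is incomplete but geodesically convex \cite{Wol87}.

For maps of low rank we need a factorization statement of the kind proved by Jost--Yau \cite{JY83} and Carlson--Toledo \cite{CT89}. Since our target need not be complete or locally symmetric, we give a proof. Its second half follows Totaro \cite{Tot00}.

\begin{proposition}\label{RankTwo} In Theorem \ref{Harmonic}, suppose that the image $\G'$ of $\theta$ is torsion-free, and regard $u$ as a map $X\to\mathcal D/\G'$. If $u$ has rank at most $2$ everywhere, then there are a fibration $f:X\to C$ and a nonempty open set $O\subset C$ such that $u$ is constant on each fiber over $O$. In particular $\theta$ factors through $\pi_1^{\orb}(C)$.
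\end{proposition}

\begin{proof} The group $\G'$ acts properly and is not virtually cyclic. So by (H2) the rank equals $2$ on a nonempty open set $X^\circ$. By (\ref{SiuIdentity}), at each point either $du$ is complex linear, or it is antilinear, or all the $\partial u^\alpha$ and $\partial\overline{u^\beta}$ are multiples of one $(1,0)$-form. At points of $X^\circ$, each alternative shows that $\ker du$ is a complex hyperplane. Hence the components of the fibers of $u$ foliate $X^\circ$ by complex hypersurfaces.

By Sard's theorem in the form \cite[3.4.3]{Fed69}, the set $u(X\setminus X^\circ)$ has two-dimensional Hausdorff measure zero, while $u(X^\circ)$ has positive measure. So some nonempty fiber of $u$ lies in $X^\circ$, and the foliation has a compact leaf $D_0$. Its holonomy is trivial, since $u$ is injective on small transversals. By Reeb stability, a neighborhood $W$ of $D_0$ is a product of $D_0$ with a disk, with compact leaves $D_s$.

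We claim that some holomorphic map $h$ from $X$ onto a curve is constant on every $D_s$. There are two cases.

\smallskip\noindent
\textbf{Case 1:} A nonzero holomorphic $1$-form on $X$ restricts to zero on $D_0$. Let $h$ be the map from $X$ to the quotient of $\Alb(X)$ by the image of $\Alb(D_0)$. It is not constant. On each $D_s$ it is null-homotopic, hence constant. So $h$ has complex rank at most $1$ on $W$, and therefore everywhere.

\smallskip\noindent
\textbf{Case 2:} There is no such form. Then $\Pic^0(X)\to\Pic^0(D_0)$ has finite kernel. For distinct $s,s'\neq0$ the bundle $\mathcal O(D_s-D_{s'})$ lies in this kernel. Hence a positive multiple of $D_s-D_{s'}$ is the divisor of a meromorphic function $h$, which is a holomorphic map to $\PP^1$ since $D_s\cap D_{s'}=\emptyset$. On every leaf other than $D_{s'}$ it has no poles, so it is constant.

\smallskip
Let $f$ be the Stein factorization of $h$, and let $O$ be the set of regular values of $f$ in $f(W)$. A fiber over $O$ is a connected smooth hypersurface containing some $D_s$, so it equals $D_s$. The last assertion follows from (\ref{OrbSequence}).
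\end{proof}

The third restriction is needed only for Theorem \ref{Counter}.

\begin{thm}[Simpson {\cite[\S\S 1, 2, 4]{Sim92}}]\label{Simpson} The group $\C^*$ acts on the isomorphism classes of semisimple complex local systems on a compact K\"ahler manifold. The action commutes with holomorphic pullback. It preserves rank, irreducibility and the dimensions of the cohomology groups. Every fixed point underlies a polarized complex variation of Hodge structure.
\end{thm}

We use it to make a fundamental group determine the complex structure of a curve. The principle that isolated points of $\C^*$-invariant sets are variations of Hodge structure is Simpson's; see \cite{Ar17} for related restrictions on fibered groups.

\begin{proposition}\label{Rigid} Let $C=\Hy^2/\G$ be a closed Riemann surface with $\pi_1(C)=\G$. Let $L$ be a two-dimensional complex representation of $\G$ whose projectivization is the inclusion $\G\subset\PSL_2(\R)$. Let $\theta:\pi_1(X)\to\G$ have image of finite index and finitely generated kernel $N$. If the $\pi_1(X)$-module $H_1(N;\C)$ surjects onto $L$, then $\theta$ is induced by a holomorphic or antiholomorphic map $X\to C$.
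\end{proposition}

\begin{proof} Let $\G'$ be the image of $\theta$. By Theorem \ref{Fibration}, $\theta$ is induced by a fibration $f:X\to C'$ with $\pi_1(C')=\G'$. If $M$ is an irreducible local system of rank two on $C'$, then $H^2(C';M)=0$ and $\dim H^1(C';M)=-2\chi(C')$. The five-term exact sequence gives
\[\dim H^1(X;f^*M)=-2\chi(C')+\dim\Hom_{\G'}(H_1(N;\C),M).\]
So the set of those $M$ which are quotients of $H_1(N;\C)$ is $\C^*$-invariant. This set is finite, and $\C^*$ has no proper subgroup of finite index. Hence each of its elements is fixed, and $L$ underlies a polarized variation of Hodge structure on $C'$.

Since $L$ is not unitary on $\G'$, the polarization has signature $(1,1)$. Its isotropic lines form a $\G'$-invariant circle in $\PP(L)$, which must be the limit set $\R\PP^1$. The Hodge filtration thus gives a $\G'$-equivariant holomorphic map from $\wt{C'}$ to the upper or the lower half-plane. It descends to a holomorphic or antiholomorphic map $C'\to C$, which we compose with $f$.
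\end{proof}

\section{Subgroups of $\Mod(\Sigma_g)$ and families}

We recall the relation between Teichm\"uller spaces and families; see \cite{FM12} and \cite{Be73}. The orientation-preserving subgroups $\Aut^+(S_g)$ and $\Out^+(S_g)$ are the mapping class groups $\Mod(\Sigma_{g,1})$ and $\Mod(\Sigma_g)$. Both are virtually torsion-free. We identify $S_g$ with its group of inner automorphisms, which is the point-pushing subgroup. The whole of $\Aut(S_g)$ acts on $\T_{g,1}$, and the elements outside $\Aut^+(S_g)$ act antiholomorphically.

The forgetful map $\pi:\T_{g,1}\to\T_g$ is an equivariant holomorphic submersion. Its fiber over a marked curve is the universal cover of that curve, on which $S_g$ acts by deck transformations. Thus $\mathcal V=\T_{g,1}/S_g\to\T_g$ is the universal family. Suppose that $u:\wt X\to\T_{g,1}$ is holomorphic and equivariant for $\theta:\pi_1(X)\to\Aut^+(S_g)$. Then
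\begin{equation}\label{Pullback}
\mathcal C=(\wt X\times_{\T_g}\mathcal V)/\pi_1(X)\longrightarrow X
\end{equation}
is a family, $u$ defines a section of it, and the monodromy on the pointed fiber is $\theta$.

We need two criteria for largeness. The second is a form of Shiga's theorem \cite{Shi97}.

\begin{lemma}\label{Large} Let $X$ be a compact K\"ahler manifold.
\begin{enumerate}
\item A homomorphism $\pi_1(X)\to\Aut^+(S_g)$ whose image contains $S_g$ is large.
\item A homomorphism $\pi_1(X)\to\Mod(\Sigma_g)$ which admits a nonconstant equivariant holomorphic map $v:\wt X\to\T_g$ is large.
\end{enumerate}
\end{lemma}

\begin{proof} By Kra \cite{Kra81}, $S_g$ contains a pseudo-Anosov class. Being normal, it also contains an independent conjugate of that class. This proves (1).

Suppose the homomorphism in (2) is not large. By McCarthy--Papadopoulos \cite{MP89}, after passing to a finite cover of $X$ its image fixes a simple closed curve $\gamma$, or is trivial or infinite cyclic. In the first case consider the geodesic length function $\ell_\gamma$, which is strictly plurisubharmonic \cite{Wol87}. The function $\ell_\gamma\circ v$ descends to $X$, so it is constant, and hence $v$ is constant. In the second case $v$ descends to $X$ or to an infinite cyclic cover of $X$. Neither carries a nonconstant bounded harmonic function \cite{LS84}. Since $\T_g$ is a bounded domain, $v$ is again constant.
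\end{proof}

\section{Proof of the main theorem}

The idea is to map to $\T_{g,1}$ rather than $\T_g$. There the normal subgroup $S_g$ guarantees that a harmonic map exists, and it also prevents this map from factoring through a curve unless the monodromy is finite. Put $\theta=\kappa\circ\phi$. By (\ref{Pullback}), Theorem \ref{Main} follows from the next statement.

\begin{proposition}\label{Holo} Under the hypotheses of Theorem \ref{Main}, and after possibly reversing the orientation of $\Sigma_g$, the image of $\theta$ lies in $\Aut^+(S_g)$ and there is a $\theta$-equivariant holomorphic map $u:\wt X\to\T_{g,1}$.
\end{proposition}

\begin{proof} \textbf{Case 1:} $\rho(Q)$ is infinite. Let $X^+\to X$ be the cover of degree at most two defined by $\theta^{-1}(\Aut^+(S_g))$. Lemma \ref{Large} and Theorem \ref{Harmonic} give a pluriharmonic map $u:\wt X\to\T_{g,1}$ which is equivariant under $\pi_1(X^+)$.

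Suppose that $u$ has rank at most $2$ everywhere. Choose a finite cover $X'\to X^+$ such that $\theta(\pi_1(X'))$ is torsion-free. By Proposition \ref{RankTwo}, the restriction of $\theta$ factors as
\[\pi_1(X')\twoheadrightarrow\pi_1^{\orb}(C)\to\Aut^+(S_g).\]
The group $\phi^{-1}(S_g)$ is finitely generated, because $S_g$ and $\ker\phi$ are. So $N=\phi^{-1}(S_g)\cap\pi_1(X')$ is a finitely generated normal subgroup of $\pi_1(X')$, and $\theta(N)$ is a finite index subgroup of $S_g$. It follows that $\pi_1^{\orb}(C)$ is Fuchsian, and that the image of $N$ in it is infinite, finitely generated and normal. This image therefore has finite index. Then $\theta(N)$ has finite index in $\theta(\pi_1(X'))$, so $\rho(Q)$ is finite, a contradiction.

Hence $u$ has rank at least $3$ somewhere, and it is holomorphic or antiholomorphic. Reversing the orientation of $\Sigma_g$ conjugates the complex structure of $\T_{g,1}$, so we may assume that $u$ is holomorphic. If there were an element $\gamma\in\pi_1(X)\setminus\pi_1(X^+)$, then $\theta(\gamma)^{-1}\circ u\circ\gamma$ would be an antiholomorphic $\pi_1(X^+)$-equivariant map. By (H3) it would equal $u$, which is absurd since $u$ is not constant. So $X^+=X$.

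\smallskip\noindent
\textbf{Case 2:} $\rho(Q)$ is finite. Let $X'\to X$ be the finite regular cover with fundamental group $\phi^{-1}(S_g\times\ker\rho)$. Then $\theta$ maps $\pi_1(X')$ onto $S_g$. Its kernel is an extension of $\ker\rho$ by $\ker\phi$, so it is finitely generated. By Theorem \ref{Fibration}, $\theta|_{\pi_1(X')}$ is induced by a fibration $f:X'\to C$. Orient $\Sigma_g$ so that the resulting marking of $C$ preserves orientation, and let $u:\wt X\to\wt C$ be the equivariant lift of $f$.

Let $\gamma\in\pi_1(X)$ act on $X'$ as a deck transformation. Since $\ker\theta$ is normal in $\pi_1(X)$, the restriction of $f\circ\gamma$ to a smooth fiber of $f$ lifts to the disk $\wt C$, and so it is constant. Hence $\gamma$ descends to an automorphism of $C$, and there is a unique holomorphic automorphism $\wt\gamma$ of $\wt C$ with $u\circ\gamma=\wt\gamma\circ u$. By uniqueness, $\gamma\mapsto\wt\gamma$ is a homomorphism which agrees with $\theta$ on $\pi_1(X')$. Therefore $\wt\gamma$ normalizes $S_g$ and induces the automorphism $\theta(\gamma)$.

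It follows that $\theta(\gamma)$ preserves orientation and fixes the point $[C]\in\T_g$. Its action on $\pi^{-1}([C])=\wt C$ is $\wt\gamma$, since $S_g$ has trivial centralizer in $\Aut(\wt C)$. So $u$, viewed as a map to this fiber, is the required map.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Monodromy}] The total space of a family over a closed Riemann surface is K\"ahler, which gives one direction of (1). Conversely, let $E=\pi_1(X)$ and let $\mathcal C\to X$ be given by Theorem \ref{Main}. Let $X'\to X$ be the regular cover defined by the action on $H_1(S_g;\Z/3)$, with finite deck group $\Delta$. The classifying map from $X'$ to the fine moduli space $\mathcal M_g[3]$ of curves with level $3$ structure is $\Delta$-equivariant. Let $X'\to W\to\mathcal M_g[3]$ be its Stein factorization. As $\mathcal M_g[3]$ is quasi-projective, $W$ is a normal projective variety, and it carries a $\Delta$-equivariant family.

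By Serre \cite{Ser58}, $\Delta$ acts freely on a simply connected projective manifold $P$ of positive dimension. We obtain a family over $(W\times P)/\Delta$. The two maps
\[X\longleftarrow(X'\times P)/\Delta\longrightarrow(W\times P)/\Delta\]
are proper with connected fibers, so they are surjective on fundamental groups. The two families have the same pullback to the middle space, so both have monodromy group $\rho(Q)$. By the Lefschetz theorem, a general complete intersection curve in the normal projective variety $(W\times P)/\Delta$ is smooth and carries its whole fundamental group. Restricting the family to this curve proves (1).

For (2), realize $\rho(Q)$ by a family over a closed curve. By Deligne \cite[4.2.9]{De71}, the Zariski closure of its action on $H_1(S_g;\C)$ has semisimple identity component. A virtually solvable action therefore has finite image. Over a finite cover of the base the period map then lifts to Siegel space, so it is constant. By Torelli's theorem the family is isotrivial, and $\rho(Q)$ is finite.
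\end{proof}

\section{Realization by Kodaira fibrations}

To prove Theorem \ref{Realization} we move the family from $X$ to a given base. In the next proposition the map $h$ need not be surjective.

\begin{proposition}\label{Descent} In Theorem \ref{Main}, suppose that $Q=\pi_1(B)$ for a compact K\"ahler manifold $B$, and that $\pi_1(X)\to Q$ is induced by a holomorphic map $h:X\to B$. Then $(\ref{Extension})$ is the sequence of fundamental groups of a family $\mathcal C_B\to B$, and $h$ lifts to a holomorphic map $X\to\mathcal C_B$ inducing $\phi$.
\end{proposition}

\begin{proof} Let $u$ be given by Proposition \ref{Holo}, let $v=\pi\circ u$, and let $\wt h:\wt X\to\wt B$ be the equivariant lift of $h$. We claim that $v=w\circ\wt h$ for a $\rho$-equivariant holomorphic map $w:\wt B\to\T_g$. If $v$ is constant, take $w$ to be the same constant. Otherwise $\rho$ is large by Lemma \ref{Large}, and we let $w$ be the pluriharmonic map of Theorem \ref{Harmonic}. Then $w\circ\wt h$ is pluriharmonic, so it equals $v$ by (H3).

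It remains to see that $w$ is holomorphic. It is not antiholomorphic, since $v$ is not, so we may assume that it has rank at most $2$. Pass to corresponding finite covers of $B$ and $X$ on which the monodromy group is torsion-free. Proposition \ref{RankTwo} gives a fibration $f:B\to C$ with $\pi_1^{\orb}(C)$ infinite, such that $w=w_0\circ f$ over an open set $O\subset C$. The group $\pi_1(X)$ surjects onto $\pi_1^{\orb}(C)$, whereas the fundamental group of a single fiber has finite image. So $f\circ h$ is not constant, and it has a holomorphic section over some disk in $O$. Composing this section with $v$ shows that $w_0$ is holomorphic on the disk. The claim now follows from (H1).

The manifold $\wt B\times_{\T_g}\T_{g,1}$ is a disk bundle over $\wt B$. The group $E$ acts on it freely and properly through $E\to Q\times\Aut^+(S_g)$. The quotient is the required family $\mathcal C_B$, and $(\wt h,u)$ descends to the required lift.
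\end{proof}

\begin{proof}[Proof of Theorem \ref{Realization}] Every space in a tower of families over a point is compact K\"ahler, so the condition is sufficient. Conversely, let $E=\pi_1(X)$. Suppose that we have built $B_{k-1}$ and a holomorphic map $X\to B_{k-1}$ inducing $E\to E/N_{n-k+1}$; for $k=1$ this is the constant map. Since $N_{n-k}$ is finitely generated, Proposition \ref{Descent} applies to $\phi:E\to E/N_{n-k}$. It produces $B_k$ and a holomorphic map $X\to B_k$. After $n$ steps we have the tower, together with a holomorphic map $h:X\to B_n$ which is an isomorphism on fundamental groups.

If $X$ is aspherical then $h$ is a homotopy equivalence, so it has degree one. The K\"ahler class of $X$ is pulled back from $B_n$, so $h$ has no fiber of positive dimension. A finite holomorphic map of degree one onto a manifold is biholomorphic.
\end{proof}

\section{A line arrangement and its covers}

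We now turn to Theorem \ref{Counter}. In this section we find a projective surface $Z$ whose fundamental group has $S_6$ as a direct factor, although $Z$ is birationally determined by maps which kill that factor.

Put $a=\cot(2\pi/5)$, $b=\cot(\pi/5)$, $c=a+b$ and $I=\{\pm a,\pm b\}$. Until the next section we use only that $0<a<b$. On $\C^2$ take coordinates $x,y$ and let $t=y-x$. Consider the arrangements of lines
\begin{align*}
\A_1&=\{x=-b,\ x=-a,\ y=a,\ y=b,\ t=c\},\\
\A_2&=\{x=b,\ x=a,\ y=-a,\ y=-b,\ t=-c\}.
\end{align*}
Each consists of the sides and one diagonal of a square; see Figure \ref{Fig}. Let $\A=\A_1\cup\A_2$, and let $\A_0$ be the set of its eight horizontal and vertical lines. Write $U$ and $U_i$ for the complements of $\A$ and $\A_i$ in $\C^2$. Let $G=\pi_1(U)$, based at the origin.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.75]
\fill[gray!25] (-1.6,.8) rectangle (-.8,1.6);
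\fill[gray!25] (.8,-1.6) rectangle (1.6,-.8);
\foreach \p in {-1.6,-.8,.8,1.6}{\draw (\p,-2.8)--(\p,2.8); \draw (-2.8,\p)--(2.8,\p);}
\draw[thick] (-2.8,-.4)--(.4,2.8);
\draw[thick] (-.4,-2.8)--(2.8,.4);
\node[left] at (-2.8,-.4) {$t=c$};
\node[right] at (2.8,.4) {$t=-c$};
\fill (0,0) circle (2pt);
\end{tikzpicture}
\caption{The arrangement $\A$, not to scale. The two diagonals meet on the line at infinity.}
\label{Fig}
\end{figure}

We first name some subgroups of $G$. The loops in $U$ which stay on the complex $x$-axis and satisfy
\[-c<\re x\leq0,\qquad 0\leq\re x<c,\qquad \re x\leq0,\qquad \re x\geq0\]
form subgroups $A_1$, $A_2$, $\wh A_1$, $\wh A_2$, respectively. The loops which stay on the $y$-axis and satisfy
\[0\leq\re y<c,\qquad -c<\re y\leq0,\qquad \re y\geq0,\qquad \re y\leq0\]
form subgroups $B_1$, $B_2$, $\wh B_1$, $\wh B_2$. The symmetry $(x,y)\mapsto(-x,-y)$ exchanges the indices $1$ and $2$. The symmetry $(x,y)\mapsto(-y,-x)$ exchanges the letters $A$ and $B$.

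Let $\Omega\subset\C$ be the complement of the four closed rays going vertically downwards from $I$, and let $S=U\cap(\Omega\times\Omega)$. The map $t:S\to\C\setminus\{\pm c\}$ is an isomorphism on fundamental groups. Indeed, translation by $(is,is)$ with $s\geq0$ preserves $S$ and $t$, and it moves any loop into $S\cap\{\im x>0,\ \im y>0\}$. On this subset $t$ is a trivial bundle whose fibers are half-planes. Let $\mu_1,\mu_2\in G$ be the images of the elements of $\pi_1(S)$ which correspond to a loop about $c$ in $\{\re t\geq0\}$ and a loop about $-c$ in $\{\re t\leq 0\}$. They are meridians of the two diagonals. Van Kampen's theorem on the axes gives
\[\wh A_i=\langle A_i,\mu_i\rangle,\qquad\wh B_i=\langle B_i,\mu_i\rangle.\]
Put $G_i=\langle A_i,B_i,\mu_i\rangle$ and $\Phi=\langle\mu_1,\mu_2\rangle$.

\begin{lemma}\label{Relations} \leavevmode
\begin{enumerate}
\item The kernel of $x_*:G\to\pi_1(\C\setminus I)$ is $\langle\wh B_1,\wh B_2\rangle$, and $G=\langle G_1,G_2\rangle$.
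\item For $i\neq j$, the group $A_i$ commutes with $\wh B_j$, and $B_i$ commutes with $\wh A_j$.
\item The subgroups $\wh A_i$, $\wh B_i$ and $\langle A_i,B_i\rangle$ are normal in $G_i$.
\end{enumerate}
\end{lemma}

\begin{proof} (1) The map $x:U\to\C\setminus I$ is a surjective submersion with connected fibers. It is a fiber bundle away from finitely many nonzero values. So the kernel of $x_*$ is the image of the fundamental group of the fiber over $0$ \cite[Lemma 1.5]{Nor83}. The groups $A_1$ and $A_2$ generate the quotient.

(2) By symmetry it is enough to treat $A_2$ and $\wh B_1$. Let $\chi:\R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,b]$ and to $1$ on $[c,\infty)$. On the product
\[\{x:\ 0\leq\re x<c,\ x\neq a,b\}\times\{y:\ \re y\geq0,\ y\neq a,b,c\}\]
consider the map $(x,y)\mapsto(x,y')$, where $y'=y+\chi(\re y)\,x$. It is the identity on both axes, so we need only check that it takes values in $U$. Either $y'=y$ or $\re y'>b$, so $y'\notin I$. Either $y'-x=y$ or $\re(y'-x)\leq\re y<c$, so $y'-x\neq c$. Finally $\re(y'-x)\geq-\re x>-c$.

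(3) By symmetry take $i=1$. The map $x:U_1\to\C\setminus\{-a,-b\}$ is a bundle with fibers $\C\setminus\{a,b,x+c\}$. Let $W$ be the part of $U_1$ where $-c<\re x\leq0$ and $\re y\geq0$. It is a bundle over a twice punctured strip, with section $y=0$. Its inclusion in $U_1$ is a homotopy equivalence on base and fiber. Moreover $W\subset U$, and the image of $\pi_1(W)$ in $G$ is $\langle A_1,\wh B_1\rangle=G_1$. Hence $G_1\to\pi_1(U_1)$ is an isomorphism, and we may check normality in $\pi_1(U_1)$.

Each of the functions $y$, $x$, $t$ on $U_1$ is a fiber bundle with connected fibers away from finitely many nonzero values. The preimage of the remaining values is Zariski open, so its fundamental group surjects onto $\pi_1(U_1)$. Therefore the fiber over $0$ carries a normal subgroup of $\pi_1(U_1)$. For $y$ and $x$ these subgroups are $\wh A_1$ and $\wh B_1$. For $t$ the fiber is $\{(s,s):s\notin I\}$. Its loops with $0\leq\re s<c$ are moved onto the $y$-axis by the homotopy $(\lambda s,s)$, $0\leq\lambda\leq1$, which stays in $U_1$. Its loops with $-c<\re s\leq0$ are moved onto the $x$-axis by $(s,\lambda s)$. So the subgroup is $\langle A_1,B_1\rangle$.
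\end{proof}

Next we recall Hirzebruch's covers of exponent five \cite{Hir83}. Let $\B$ be an arrangement of $n$ affine lines, not all parallel. Add the line at infinity, and blow up all points of $\PP^2$ which lie on at least three lines. Call the strict transforms of the lines and the exceptional curves the \emph{boundary curves}. Adjoin to $\C(x,y)$ a fifth root $r_\ell$ of the equation $\ell$ of each line of $\B$. The normalization $Z(\B)$ of the blown-up plane in this field is a smooth projective surface, ramified to order five along every boundary curve. Let $\Pi(\B)$ be the fundamental group of the complement of $\B$ modulo the fifth powers of the meridians of all boundary curves. Then
\[\pi_1(Z(\B))=\ker\big(\Pi(\B)\to(\Z/5)^n\big).\]
For $\B\subset\A$ there are natural surjections $Z(\A)\to Z(\B)$ and $\Pi(\A)\to\Pi(\B)$. The strict transform of a boundary curve for $\B$ is a boundary curve for $\A$. So the kernel of the second map is normally generated by the meridians of the lines in $\A\setminus\B$.

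Write $Z=Z(\A)$, $\Pi=\Pi(\A)$ and $Z_i=Z(\A_i)$. The surface $Z_0$ is a blow-up of $C\times C$, where from now on $C$ is the curve with function field $\C\big((x-p)^{1/5}:p\in I\big)$. Together with the line at infinity, each of $\A_1$ and $\A_2$ is a complete quadrilateral. Hence the following applies to $Z_1$ and $Z_2$.

\begin{thm}[Hirzebruch \cite{Hir83}]\label{Ball} The cover of exponent five associated with the complete quadrilateral is a quotient of the complex hyperbolic plane by a torsion-free cocompact lattice.
\end{thm}

Let $q:Z\to Z_1\times Z_2\times C\times C$ be the natural map. The splitting below is in the spirit of Fan's product decompositions of arrangement groups \cite{Fan97}.

\begin{proposition}\label{Split} We have $\pi_1(Z)=K\times Q_0$, where:
\begin{enumerate}
\item $K\cong S_6$ and $q_*(K)=1$;
\item the kernel of $q_*$ on $Q_0$ is abelian;
\item each of the two homomorphisms $Q_0\to\pi_1(C)$ has finitely generated kernel.
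\end{enumerate}
\end{proposition}

\begin{proof} By Lemma \ref{Relations}, the group $\langle A_1,B_1\rangle$ is normalized by $\mu_1$ and centralized by $\mu_2$. So it is centralized by $[\Phi,\Phi]$. The same holds for $\langle A_2,B_2\rangle$. These two groups and $\Phi$ generate $G$, and therefore $[\Phi,\Phi]$ is normal in $G$. Let $K$ be its image in $\Pi$. Being generated by commutators, $K$ lies in $\pi_1(Z)$.

Let $T$ be the $(5,5,5)$ triangle group, that is, $\pi_1(\C\setminus\{\pm c\})$ modulo the fifth powers of loops about $c$, $-c$ and $\infty$. The function $t$ sends every boundary meridian to a conjugate of a power of one of these loops, so it induces $t_*:\Pi\to T$. We claim that $t_*$ maps the image of $\Phi$ isomorphically onto $T$. For this, the three relations of $T$ must hold in $\Pi$, and $\mu_1^5=\mu_2^5=1$ hold by definition. The loop about $\infty$ is represented in $S$ by $x=iR$, $|t|=r$, with $R\gg r\gg0$. The common point at infinity of the two diagonals has been blown up. The functions $t/x$ and $1/t$ are coordinates near the point where its exceptional curve meets the line at infinity, and they define these two curves. Our loop lies in a small bidisk of this chart. So it is a product of powers of two commuting boundary meridians, and its fifth power is trivial in $\Pi$. This proves the claim.

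Thus $t_*$ maps $K$ isomorphically onto $[T,T]$. This is the fundamental group of the Fermat quintic curve, which has genus six. Since $t_*(\pi_1(Z))\subset[T,T]$, the normal subgroup $K$ is a retract of $\pi_1(Z)$. Hence $\pi_1(Z)=K\times Q_0$, with $Q_0=\pi_1(Z)\cap\ker t_*$. Each map $\Pi\to\Pi(\A_i)$ kills $\mu_1$ or $\mu_2$, so it kills $K$. This proves (1).

For (2) we work in $\Pi/K$, where $\mu_1$ and $\mu_2$ commute. For $i=0,1,2$ let $M_i$ be the kernel of $\Pi/K\to\Pi(\A_i)$. For $i=1,2$ let $P_i$ be the image of the normal closure of $\mu_i$ in $G_i$. By Lemma \ref{Relations}(3), $P_1$ lies in the images of both $\wh A_1$ and $\wh B_1$. So it commutes with $B_2$ and with $A_2$. It also commutes with $\mu_2$, as all of $G_1$ now does. Thus $P_1$ is normalized by $G_1$ and centralized by $G_2$, and hence it is normal. Its centralizer is then normal and contains a meridian of each line of $\A_2$, so it contains $M_1$. In the same way $P_2$ is normal and commutes with $M_2$. It follows that $M_0=P_1P_2$, and that $M_0$ commutes with $M_1\cap M_2$. So $M_0\cap M_1\cap M_2$ is abelian, and the kernel in (2) embeds in it.

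For (3), let $\G_I$ be $\pi_1(\C\setminus I)$ modulo the fifth powers of loops about the five punctures, so that $\pi_1(C)\subset\G_I$. These loops are the images under $x$ of meridians of the vertical lines and of the line at infinity. By Lemma \ref{Relations}(1), the kernel of $x_*:\Pi\to\G_I$ is therefore the image of $\langle\wh B_1,\wh B_2\rangle$, which is finitely generated. It remains finitely generated after intersecting with the finite index subgroup $\pi_1(Z)$ and dividing by $K$. The case of $y$ is symmetric.
\end{proof}

\section{A quotient which is not K\"ahler}

We enlarge $Q_0$ by an abelian group, chosen so that Proposition \ref{Rigid} applies. This is where the values of $a$ and $b$ enter. The next lemma is a case of the hypergeometric construction of modular embeddings for triangle groups \cite{CW90}.

\begin{lemma}\label{Jacobian} There is a smooth projective family of abelian varieties $J\to C$, with a zero section, which has the following property. If $V$ is the first integral homology of a fiber, then $V\otimes\C$ has a two-dimensional $\pi_1(C)$-summand $L$ whose projectivization is the uniformizing representation of $C$.
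\end{lemma}

\begin{proof} The function $(x+i)/(x-i)$ sends $I\cup\{\infty\}$ onto the fifth roots of unity. So
\[z=\Big(\frac{x+i}{x-i}\Big)^5:C\to\PP^1\]
has ramification index five at every point over $0,1,\infty$, and it is unramified elsewhere. In other words, it is an orbifold covering of $\Hy^2/T$.

For $z\neq0,1,\infty$ consider the curve of genus four given by $v^5=s(s-1)(s-z)$. Under the automorphism of order five its complex first homology splits into four local systems of rank two. For $k=1,\dots,4$, the periods of $(s(s-1)(s-z))^{-k/5}ds$ identify the $k$th one with the solutions of the hypergeometric equation with exponents
\[\{0,\,1-2k/5\}\ \text{ at $0$ and at $1$},\qquad\{k/5,\,3k/5-1\}\ \text{ at }\infty\]
(see \cite{DeMo86}). The exponents lie in $\frac15\Z$, and at no singular point is their difference an integer. So each local monodromy has order five, and it becomes trivial after pullback to $C$. The period map of the Jacobians then extends over all of $C$, since Siegel space is a bounded domain. This gives $J$. For $k=2$ the three exponent differences are all $1/5$. By Schwarz's theorem the projective monodromy of this summand uniformizes $\Hy^2/T$, and hence $C$.
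\end{proof}

\begin{proof}[Proof of Theorem \ref{Counter}] Let $X\to Z$ be the pullback of $J\times J$ under $Z\to C\times C$. It is a smooth projective variety, and a torus bundle with a section. By Proposition \ref{Split}(1),
\[\pi_1(X)=(V\oplus V)\rtimes\pi_1(Z)\cong S_6\times Q,\qquad\text{where } Q=(V\oplus V)\rtimes Q_0.\]
In particular $Q$ is finitely presented. Suppose that a finite index subgroup of $Q$ is the fundamental group of a compact K\"ahler manifold $Y$. Passing to a finite cover, we may assume that
\[\pi_1(Y)=(mV\oplus mV)\rtimes Q_1,\]
with $m\geq1$ and $Q_1$ of finite index in $Q_0$. Projection to $Q_1$ followed by $q_*$ gives
\[\theta=(\theta_1,\theta_2,\theta_x,\theta_y):\pi_1(Y)\to\pi_1(Z_1)\times\pi_1(Z_2)\times\pi_1(C)\times\pi_1(C).\]
Each component has image of finite index, because each component of $q$ is surjective. By Proposition \ref{Split}(2), $\ker\theta$ is solvable. We will contradict this by mapping a modification of $Y$ onto $Z$.

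\smallskip\noindent
\textbf{Step 1:} Each component of $\theta$ is induced by a surjective map $f_1$, $f_2$, $f_x$ or $f_y$ which is holomorphic or antiholomorphic.

Let $i\in\{1,2\}$. The finite cover of $Z$ with fundamental group $K\times Q_1$ maps to the aspherical surface $Z_i$ with nonzero degree. On fundamental groups this map factors as $K\times Q_1\to Q_1\subset\pi_1(Y)\to\pi_1(Z_i)$. So $\theta_i^*$ is nonzero on $H^4(\pi_1(Z_i);\Q)$, and $\theta_i$ cannot factor through the orbifold fundamental group of a curve. By Theorem \ref{Ball} we may apply Theorem \ref{Harmonic} and Proposition \ref{RankTwo}. The harmonic map $f_i$ inducing $\theta_i$ must have rank at least $3$ somewhere. It is therefore holomorphic or antiholomorphic, and surjective.

The kernel of $\theta_x$ is $N=(mV\oplus mV)\rtimes N_1$, where $N_1$ is the kernel of $\theta_x$ on $Q_1$. It is finitely generated by Proposition \ref{Split}(3). As $N_1$ acts trivially on the first copy of $mV$, projection to that copy is a $\pi_1(Y)$-equivariant homomorphism $N\to mV$. Hence $H_1(N;\C)$ surjects onto $L$, and Proposition \ref{Rigid} gives $f_x$. The same argument gives $f_y$.

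\smallskip\noindent
\textbf{Step 2:} The four maps lift to a dominant meromorphic map $Y\dashrightarrow Z$.

The roots $r_\ell$ of the two vertical lines of $\A_i$ generate the function field of a Fermat quintic $F$. Both $Z_i$ and $C$ map onto $F$, and the two resulting maps $Z\to F$ are equal. So the two maps $Y\to F$ obtained from $f_i$ and $f_x$ are homotopic. They are harmonic and surjective, so by (H3) they coincide. The same holds for $f_i$ and $f_y$, using the horizontal lines of $\A_i$. In particular the four maps are all holomorphic or all antiholomorphic. Replacing $Y$ by its conjugate if necessary, we assume that they are holomorphic.

Now pull back to $Y$ the functions $x$, $y$ and $r_\ell$, $\ell\in\A$. We have just seen that whenever one of them is defined on several of the four factors, its pullbacks agree. We thus obtain meromorphic functions on $Y$ which satisfy $r_\ell^5=\ell(x,y)$ for all ten lines. These equations define a birational model of $Z$. So we get a meromorphic map $\psi:Y\dashrightarrow Z$ with $q\circ\psi=(f_1,f_2,f_x,f_y)$. It is dominant because $f_1$ is surjective.

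\smallskip\noindent
\textbf{Step 3:} After blowing up $Y$ along smooth centers, which does not change its fundamental group, $\psi$ is holomorphic and surjective. So the image of $\psi_*:\pi_1(Y)\to K\times Q_0$ has finite index. Since $\theta=q_*\circ\psi_*$ and $q_*(K)=1$, the group $\psi_*^{-1}(K)$ lies in $\ker\theta$ and is solvable. But it surjects onto a finite index subgroup of $K\cong S_6$. This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar17} D. Arapura, \emph{Toward the structure of fibered fundamental groups of projective varieties}, J. \'Ec. polytech. Math. 4 (2017).

\bibitem{Be73} L. Bers, \emph{Fiber spaces over Teichm\"uller spaces}, Acta Math. 130 (1973).

\bibitem{BZ16} C. Bregman and L. Zhang, \emph{On K\"ahler extensions of abelian groups}, arXiv:1611.09343.

\bibitem{CT89} J. Carlson and D. Toledo, \emph{Harmonic mappings of K\"ahler manifolds to locally symmetric spaces}, Publ. Math. IH\'ES 69 (1989).

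\bibitem{Cat03} F. Catanese, \emph{Fibred K\"ahler and quasi-projective groups}, Adv. Geom., special issue (2003), S13--S27.

\bibitem{CW90} P. Cohen and J. Wolfart, \emph{Modular embeddings for some non-arithmetic Fuchsian groups}, Acta Arith. 56 (1990).

\bibitem{DM21} G. Daskalopoulos and C. Mese, \emph{Rigidity of Teichm\"uller space}, Invent. Math. 224 (2021); arXiv:1502.03367.

\bibitem{DW03} G. Daskalopoulos and R. Wentworth, \emph{Classification of Weil--Petersson isometries}, Amer. J. Math. 125 (2003).

\bibitem{De71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{DeMo86} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).

\bibitem{Fan97} K.-M. Fan, \emph{Direct product of free groups as the fundamental group of the complement of a union of lines}, Michigan Math. J. 44 (1997).

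\bibitem{FM12} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{Fed69} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{Har67} P. Hartman, \emph{On homotopic harmonic maps}, Canad. J. Math. 19 (1967).

\bibitem{Hil00} J. Hillman, \emph{Complex surfaces which are fibre bundles}, Topology Appl. 100 (2000).

\bibitem{Hir83} F. Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, in: Arithmetic and geometry, Vol. II, Progr. Math. 36, Birkh\"auser, 1983.

\bibitem{HLPSV25} S. Hughes, C. Llosa Isenrich, P. Py, M. Stover and S. Vidussi, \emph{Profinite rigidity of K\"ahler groups: Riemann surfaces and subdirect products}, arXiv:2501.13761.

\bibitem{JY83} J. Jost and S.-T. Yau, \emph{Harmonic mappings and K\"ahler manifolds}, Math. Ann. 262 (1983).

\bibitem{Kap98} M. Kapovich, \emph{On normal subgroups in the fundamental groups of complex surfaces}, preprint, 1998.

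\bibitem{Kot99} D. Kotschick, \emph{On regularly fibered complex surfaces}, Geom. Topol. Monogr. 2 (1999).

\bibitem{Kra81} I. Kra, \emph{On the Nielsen--Thurston--Bers type of some self-maps of Riemann surfaces}, Acta Math. 146 (1981).

\bibitem{LS84} T. Lyons and D. Sullivan, \emph{Function theory, random paths and covering spaces}, J. Differential Geom. 19 (1984).

\bibitem{MP89} J. McCarthy and A. Papadopoulos, \emph{Dynamics on Thurston's sphere of projective measured foliations}, Comment. Math. Helv. 64 (1989).

\bibitem{NR01} T. Napier and M. Ramachandran, \emph{Hyperbolic K\"ahler manifolds and proper holomorphic mappings to Riemann surfaces}, Geom. Funct. Anal. 11 (2001).

\bibitem{Nic21} F. Nicol\'as, \emph{On finitely generated normal subgroups of K\"ahler groups}, arXiv:2102.01128.

\bibitem{Nor83} M. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

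\bibitem{Sam78} J. H. Sampson, \emph{Some properties and applications of harmonic mappings}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem{Sch86} G. Schumacher, \emph{Harmonic maps of the moduli space of compact Riemann surfaces}, Math. Ann. 275 (1986).

\bibitem{Ser58} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958.

\bibitem{Shi97} H. Shiga, \emph{On monodromies of holomorphic families of Riemann surfaces and modular transformations}, Math. Proc. Cambridge Philos. Soc. 122 (1997).

\bibitem{Sim92} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem{Siu80} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. 112 (1980).

\bibitem{Tot00} B. Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000).

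\bibitem{Wol87} S. Wolpert, \emph{Geodesic length functions and the Nielsen problem}, J. Differential Geom. 25 (1987).

\end{thebibliography}

\end{document}
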